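\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\hfk}{\widehat{HFK}}

\title{Quasi-alternating knots with $L$-space surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the only quasi-alternating knots with an $L$-space surgery are the torus knots $T(2,2n+1)$. For every other quasi-alternating knot, the second coefficient of the Alexander polynomial is strictly larger in absolute value than the first. The proof uses Donaldson's theorem, in place of a diagram, to produce a state sum.
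\end{abstract}

\maketitle

\section{Introduction}

Knot Floer homology places strong restrictions on the knots in $S^3$ which have simple Dehn surgeries. Write
\[
\Delta_K(t)=\sum_s a_s t^s
\]
for the symmetrized Alexander polynomial of $K$, so that $a_s$ is the Euler characteristic of $\hfk(K,s)$. We take Floer homology with coefficients in $\F=\Z/2$. A rational homology sphere $Y$ is an \emph{$L$-space} if $\dim\widehat{HF}(Y)=|H_1(Y)|$, and $K$ is an \emph{$L$-space knot} if some non-trivial surgery on $K$ is an $L$-space. Such a knot has $|a_s|\leq 1$ for all $s$ \cite{OS:Lens}. It is fibered \cite{Ghiggini,Ni:Fibred} and, up to mirroring, strongly quasipositive \cite{Hedden}.

Ozsv\'ath and Szab\'o showed that the only alternating $L$-space knots are the torus knots $T(2,2n+1)$ \cite{OS:Lens}. The same is expected of all \emph{thin} knots, meaning those whose knot Floer homology lies on a single diagonal (see \cite{DeYeso}). This is known in genus one \cite{Ghiggini} and genus two \cite{FRW}. The standard source of non-alternating thin knots is the class of \emph{quasi-alternating} links \cite{OS:Double,MO}. This is the smallest class which contains the unknot, and which contains $L$ whenever it contains both resolutions $L_0,L_1$ at a crossing of $L$ with $\det L=\det L_0+\det L_1$.

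The purpose of this paper is to settle the question for this class.

\begin{theorem}\label{thm:main}
A quasi-alternating knot admits an $L$-space surgery if and only if it is isotopic to $T(2,2n+1)$ for some $n\in\Z$.
\end{theorem}

Torus knots have lens space surgeries \cite{Moser}, so our task is to obstruct the remaining knots. For pretzel knots, Lidman and Moore \cite{LM} isolate a unique Kauffman state of minimal grading and count the states in the next grading by making one \emph{trade} in each tangle. In most cases this shows that the second coefficient of $\Delta_K$ is too large. For quasi-alternating knots, that coefficient always suffices.

\begin{theorem}\label{thm:second}
Let $K$ be a quasi-alternating knot of genus $g\geq1$ other than $T(2,\pm(2g+1))$. Then $|a_{g-1}|>|a_g|\geq 1$.
\end{theorem}

The difficulty is that the definition of a quasi-alternating knot gives no control over any one diagram. We work with the double branched cover $\Sigma(K)$ instead. All that we use about the cover is that it is a \emph{formal $L$-space} (see Section~\ref{subsec:formal}).

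\begin{theorem}\label{thm:definite}
Let $L$ be an oriented link such that $\Sigma(L)$ is a formal $L$-space. Suppose that $L$ has a connected Seifert surface, not a disk, whose Seifert matrix $V$ satisfies $\det V=\pm1$ and has $V+V^T$ definite. Then there are integers $k\geq 1$ and $n_1,\dots,n_k\geq2$ such that, up to a unit,
\[
\Delta_L(-t)=\prod_{j=1}^k\,(1+t+\dots+t^{n_j-1}).
\]
If $k=1$, then $L$ is isotopic to $T(2,\pm n_1)$ as an unoriented link.
\end{theorem}

Moore asked whether the double branched cover of a hyperbolic $L$-space knot can be an $L$-space (see \cite{BBG1}). Theorem~\ref{thm:definite} shows that it is never a formal one, with no assumption of thinness.

\begin{corollary}\label{cor:formal}
The conclusions of Theorem~\ref{thm:definite} hold for every non-trivial fibered, strongly quasipositive link $L$ such that $\Sigma(L)$ is a formal $L$-space. In particular, if $K$ is an $L$-space knot and $\Sigma(K)$ is a formal $L$-space, then $K=T(2,2n+1)$ for some $n$.
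\end{corollary}
\begin{proof}
A Seifert matrix $V$ of the fiber surface has $\det V=\pm1$. Boileau, Boyer and Gordon proved that if a strongly quasipositive link has an $L$-space as its double branched cover, then $|\sigma(L)|=2g(L)+|L|-1$ \cite[Theorem 1.1]{BBG1}. Thus $V+V^T$ is definite, and Theorem~\ref{thm:definite} applies. The second coefficient of $\Delta_L$ is $\pm k$, so $k=1$ for a non-trivial $L$-space knot.
\end{proof}

Theorem~\ref{thm:main} also removes the exceptional case from DeYeso's work on reducible surgeries.

\begin{corollary}\label{cor:cabling}
The cabling conjecture holds for quasi-alternating knots.
\end{corollary}
\begin{proof}
The conjecture is known for torus knots \cite{Moser} and satellite knots \cite{Scharlemann}. DeYeso proved that a thin hyperbolic knot with a reducible surgery is an $L$-space knot \cite{DeYeso}. By Theorem~\ref{thm:main}, no such knot is quasi-alternating.
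\end{proof}

\begin{remark}
For alternating knots, Theorem~\ref{thm:second} is due to Ni \cite{Ni:T2}, whose proof ends with an appeal to an alternating diagram. Our reduction to the definite case in Section~\ref{sec:qa} parallels his. The non-strict inequality $\dim\hfk(K,g-1)\geq\dim\hfk(K,g)$ has recently been established for all non-trivial knots \cite{Top}; Theorem~\ref{thm:second} determines the case of equality among quasi-alternating knots. Applying Donaldson's theorem to quasi-alternating links is an idea of Greene \cite{Greene:Thin}, and Lidman and Sivek used Dehn surgery to identify the quasi-alternating links of small determinant \cite{LS}. The new ingredient here is the action of the monodromy on the resulting lattice embedding.
\end{remark}

We do not settle the question for thin knots in general. Nor do we identify the link in Corollary~\ref{cor:formal} when $k\geq2$. The ADE conjecture of Boileau, Boyer and Gordon \cite{BBG2} predicts the following, and Corollary~\ref{cor:formal} confirms the prediction at the level of Alexander polynomials.

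\begin{conjecture}
A fibered, strongly quasipositive, quasi-alternating link is a connected sum of torus links $T(2,n)$.
\end{conjecture}

\section{Background}

Throughout, homology has integer coefficients, manifolds are smooth and oriented, and $\Z^N$ carries the standard inner product. A sublattice is \emph{primitive} if the quotient by it is torsion-free. For a lattice $\Lambda$, we write $\Lambda^*\subset\Lambda\otimes\R$ for the dual lattice.

\subsection{Formal $L$-spaces}\label{subsec:formal}
Three closed three-manifolds form a \emph{triad} if they are Dehn fillings of one manifold with torus boundary, along slopes which are pairwise at distance one. Following Greene and Levine \cite{GL}, the \emph{formal $L$-spaces} are the smallest class which contains $S^3$, and which contains $Y$ whenever $Y$ forms a triad with members $Y_0,Y_1$ such that
\[
|H_1(Y)|=|H_1(Y_0)|+|H_1(Y_1)|.
\]
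This class is closed under reversing orientation, and its members are $L$-spaces \cite[Proposition 2.1]{OS:Lens}. The double branched covers of a link and of its two resolutions at a crossing form a triad \cite{OS:Double}. Hence $\Sigma(L)$ is a formal $L$-space for every quasi-alternating link $L$.

The next lemma is essentially \cite[Lemma 3.6]{OS:Double}. We include a proof because we need to keep track of the determinants.

\begin{lemma}\label{lem:chain}
A formal $L$-space $Y$ bounds a four-manifold $P$ obtained by attaching $r\geq0$ two-handles to $B^4$. The linking matrix $Q$ is positive definite, and its leading principal minors satisfy
\[
1=d_0<d_1<\dots<d_r=|H_1(Y)|.
\]
\end{lemma}
\begin{proof}
We induct on $|H_1(Y)|$. If $|H_1(Y)|=1$, then $Y=S^3$ and we take $P=B^4$. Otherwise, write $Y=M(\gamma)$ and $Y_i=M(\gamma_i)$ for a triad as above, and let $\lambda$ be the rational longitude of $M$. The order of $H_1(M(\alpha))$ is a fixed multiple of $|\alpha\cdot\lambda|$. Orient the three slopes to pair positively with $\lambda$. We have $\gamma=\pm\gamma_0\pm\gamma_1$, and additivity of the orders forces $\gamma=\gamma_0+\gamma_1$.

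For each $i$, there is a two-handle cobordism from $Y_i$ to $Y$. Its framing, measured against the rational longitude, is
\[
(\gamma_i\cdot\gamma)\,\frac{\gamma\cdot\lambda}{\gamma_i\cdot\lambda}.
\]
Since $\gamma_0\cdot\gamma=-\gamma_1\cdot\gamma$, one of the two cobordisms is positive definite. Attach it to the four-manifold provided for $Y_i$ by induction. This adds one row and column to the linking matrix, and the new determinant is $|H_1(Y)|>|H_1(Y_i)|$.
\end{proof}

\subsection{Definite Seifert surfaces}\label{subsec:definite}
From here until the end of Section~\ref{sec:definite}, fix $L$ and $V$ as in Theorem~\ref{thm:definite}. Let $b\geq 1$ be the size of $V$, and put $Y=\Sigma(L)$.

Let $X$ be the double cover of $B^4$ branched along the pushed-in Seifert surface. It is simply connected and has boundary $Y$, and its intersection form is $V+V^T$, up to a sign convention \cite{KT}. This form is even, so $X$ is spin. After mirroring $L$, we may assume that $X$ is negative definite. After replacing $V$ by $-V$ if needed, we may assume that $G=V+V^T$ is positive definite. Let
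\[
\Lambda=(\Z^b,G)
\qquad\text{and}\qquad
\mu=V^{-1}V^T.
\]
Thus $\Lambda$ is $H_2(X)$ with the sign of its form reversed. When the Seifert surface is a fiber, $\mu$ is the homological monodromy.

\begin{lemma}\label{lem:monodromy}
The map $\mu$ is an isometry of $\Lambda$, and $1+\mu$ restricts to an isomorphism of abelian groups $\Lambda^*\to\Lambda$. Up to a unit, $\Delta_L(-t)=\det(t+\mu)$.
\end{lemma}
\begin{proof}
Since $\det V=\pm1$, the matrix $\mu$ is invertible over $\Z$. Direct multiplication gives $\mu^TV\mu=V$, and adding the transpose gives $\mu^TG\mu=G$. Next, $1+\mu=V^{-1}G$ carries $\Lambda^*=G^{-1}\Z^b$ bijectively onto $V^{-1}\Z^b=\Lambda$. Finally, $\Delta_L(t)$ is $\det(tV-V^T)=\pm\det(t-\mu)$ up to a unit.
\end{proof}

\subsection{A substitute for the black graph}
If $L$ had a special alternating diagram, then $\Lambda$ would be the cycle lattice of one of its checkerboard graphs. It would sit inside $\Z^N$, with one basis vector for each edge. Such an embedding exists without any diagram. Let $P$ and $Q$ be as in Lemma~\ref{lem:chain}.

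\begin{lemma}\label{lem:embed}
There is an isometric embedding of $\Lambda$ as a primitive sublattice of some $\Z^N$, with orthogonal complement isomorphic to $(\Z^r,Q)$.
\end{lemma}
\begin{proof}
The closed four-manifold $Z=X\cup_Y(-P)$ is simply connected and negative definite. By Donaldson's theorem \cite{Donaldson}, its intersection lattice is $\Z^N$ with the sign reversed. Since $Y$ is a rational homology sphere, $H_2(X)$ and $H_2(P)$ are orthogonal sublattices whose ranks sum to $N$.

The quotient $H_2(Z)/H_2(X)$ injects into $H_2(Z,X)\cong H^2(P)$, which is torsion-free because $H_1(P)=0$. Thus $H_2(X)$ is primitive, and so is $H_2(P)$ by the same argument. Each is therefore the orthogonal complement of the other.
\end{proof}

We refer to the standard basis vectors $e_1,\dots,e_N$ as \emph{edges}, and we let $x_i$ be the orthogonal projection of $e_i$ to $\Lambda\otimes\R$. Because $\Lambda$ is primitive, restriction of functionals $\Z^N\to\Lambda^*$ is onto. In other words, the $x_i$ generate $\Lambda^*$. Because $\Lambda$ is even and primitive, no edge lies in $\Lambda\otimes\R$. Therefore
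\begin{equation}\label{eqn:short}
|x_i|<1\quad\text{for all } i.
\end{equation}

\subsection{Counting lemmas}
The following lemma is the heart of the argument. It says that the monodromy exchanges each relevant edge for a single other edge.

\begin{lemma}\label{lem:trade}
Let $v_i=(1+\mu)x_i$. The vectors $v_i$ generate $\Lambda$. If $x_i\neq0$, then
\[
v_i=e_i\pm e_{\pi(i)}
\]
for some index $\pi(i)\neq i$.
\end{lemma}
\begin{proof}
The first statement follows from Lemma~\ref{lem:monodromy}, since the $x_i$ generate $\Lambda^*$. Suppose that $x_i\neq0$, so that $v_i\neq0$. As $\mu$ is an isometry, (\ref{eqn:short}) gives
\[
|v_i|\leq|x_i|+|\mu x_i|<2.
\]
Now $|v_i|^2$ is a positive even integer less than $4$, so $|v_i|^2=2$. Hence $v_i$ has exactly two non-zero coordinates, each equal to $\pm1$. Its $i$th coordinate is
\[
\langle e_i,v_i\rangle=\langle x_i,v_i\rangle=|x_i|^2+\langle x_i,\mu x_i\rangle=\tfrac12|v_i|^2=1.\qedhere
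\]
\end{proof}

\begin{definition}
Form a graph on the set $\{i \mid x_i\neq0\}$ by joining each $i$ to $\pi(i)$. The \emph{tangles} are the vertex sets $B_1,\dots,B_k$ of its components. The \emph{length} of $B_j$ is $n_j=|B_j|$.
\end{definition}

Note that $x_{\pi(i)}\neq0$, since $e_{\pi(i)}$ pairs non-trivially with $v_i\in\Lambda$. Thus the graph is well defined, and every $n_j\geq2$. Also $k\geq1$, because $\Lambda\neq0$.

\begin{lemma}\label{lem:tangles}
After changing the signs of some edges, $\Lambda$ is the orthogonal sum of the lattices
\[
\Lambda_j=\Big\{\sum_{i\in B_j}c_ie_i \;\Big|\; c_i\in\Z,\ \sum_{i\in B_j} c_i=0\Big\},\qquad j=1,\dots,k.
\]
The map $\pi$ permutes each $B_j$ cyclically, and $-\mu$ acts on $\Lambda_j$ by this permutation of the coordinates.
\end{lemma}
\begin{proof}
Choose a spanning tree in each component of the graph. Change the signs of edges so that the vectors $v_i$ belonging to these trees have the form $\pm(e_p-e_q)$. The vectors from the $j$th tree then generate $\Lambda_j$, so $\Lambda_j\subset\Lambda$.

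Suppose that some other $v_i$ has the form $\pm(e_p+e_q)$. Then $p$ and $q$ lie in the same tangle, so $e_p-e_q\in\Lambda$ and hence $2e_p\in\Lambda$. This contradicts (\ref{eqn:short}). Therefore $v_i=e_i-e_{\pi(i)}$ whenever $x_i\neq0$. These vectors generate $\Lambda$, so $\Lambda=\bigoplus_j\Lambda_j$.

The vector $v_i$ equals its own projection, which is $x_i-x_{\pi(i)}$. Comparing with $v_i=x_i+\mu x_i$ gives
\[
-\mu x_i=x_{\pi(i)}.
\]
For $i\in B_j$ we have $x_i=e_i-\frac1{n_j}\sum_{p\in B_j}e_p$. These vectors are distinct and $\mu$ is injective, so $\pi$ restricts to a permutation of $B_j$. It has a single orbit because $B_j$ is connected. Finally, $-\mu(e_p-e_q)=-\mu(x_p-x_q)=e_{\pi(p)}-e_{\pi(q)}$ for $p,q\in B_j$.
\end{proof}

\section{Definite links}\label{sec:definite}

We now prove Theorem~\ref{thm:definite}. Its two statements are Lemmas~\ref{lem:statesum} and~\ref{lem:onetangle}.

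\subsection{A state sum for the Alexander polynomial}
Label the elements of each tangle $B_j$ by $0,1,\dots,n_j-1$, following the cycle $\pi$. A \emph{state} $\x$ is a choice of one element from each tangle, and its grading $A(\x)$ is the sum of the chosen labels. There is a unique state $\tilde\x$ of minimal grading, namely $0$. In analogy with \cite{LM}, a \emph{trade} is a state obtained from $\tilde\x$ by replacing one chosen element $i$ with $\pi(i)$.

\begin{lemma}\label{lem:statesum}
Up to a unit,
\[
\Delta_L(-t)=\sum_{\x}t^{A(\x)}=\prod_{j=1}^k\,(1+t+\dots+t^{n_j-1}).
\]
In particular, the second coefficient of $\Delta_L$ has absolute value $k$.
\end{lemma}
\begin{proof}
A cyclic permutation of $n$ coordinates acts on the vectors of coordinate sum zero with characteristic polynomial $(t^n-1)/(t-1)$. By Lemmas~\ref{lem:monodromy} and~\ref{lem:tangles}, $\Delta_L(-t)$ is the product of these polynomials over the tangles. Expanding the product gives the sum over states. The states of grading one are the trades, and there is one trade for each tangle.
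\end{proof}

\subsection{Links with one tangle}
So far we have used only that $P$ is definite and simply connected. We now use the minors in Lemma~\ref{lem:chain} as well.

\begin{lemma}\label{lem:onetangle}
If $k=1$, then $L$ is isotopic to $T(2,\pm n_1)$ as an unoriented link.
\end{lemma}
\begin{proof}
Put $n=n_1$, so that $b_2(X)=n-1$. By Lemma~\ref{lem:tangles}, the orthogonal complement of $\Lambda$ is generated by $\sum_{i\in B_1}e_i$ and the edges outside of $B_1$. Lemma~\ref{lem:embed} therefore gives
\begin{equation}\label{eqn:complement}
(\Z^r,Q)\cong\langle n\rangle\oplus\Z^{N-n},
\end{equation}
where $\langle n\rangle$ is the rank one lattice whose generator has square $n$. In particular, $r\geq1$ and $d_r=n$.

\begin{claim}\label{claim:knot}
The manifold $Y$ is $n$-surgery on a knot $\kappa\subset S^3$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:knot}]
The two-handles of $P$ give a basis of $(\Z^r,Q)$. Let $\xi$ be the last vector of the dual basis. It is primitive in the dual lattice, and Cramer's rule gives
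\[
|\xi|^2=(Q^{-1})_{rr}=\frac{d_{r-1}}{d_r}<1.
\]
By (\ref{eqn:complement}), the dual lattice is $\langle 1/n\rangle\oplus\Z^{N-n}$. A vector of square less than one lies in the first summand, and if it is primitive then its square is $1/n$. Hence $d_{r-1}=1$. The minors increase strictly from $d_0=1$, so $r=1$. Thus $P$ consists of a single two-handle, with framing $n$.
\end{proof}

The next step is a special case of Greene's argument in \cite{Greene:Cabling}.

\begin{claim}\label{claim:unknot}
The knot $\kappa$ is the unknot.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:unknot}]
Let $c_s$ denote the coefficients of $\Delta_\kappa$, and put $t_i=\sum_{j\geq1}j\,c_{i+j}$. Since $Y=S^3_n(\kappa)$ is an $L$-space, the non-zero $c_s$ are $\pm1$ and alternate in sign, beginning with $c_{g(\kappa)}=1$ \cite{OS:Lens,OS:Genus}. Thus $t_i-t_{i+1}=\sum_{s>i}c_s\geq 0$. It follows that every $t_i\geq0$, and that $t_0\geq t_{g(\kappa)-1}=1$ if $\kappa$ is non-trivial. By \cite[Theorem 1.2]{OS:Rational}, the correction terms of $Y$ are
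\begin{equation}\label{eqn:d}
d(Y,i)=\frac{(n-2|i|)^2-n}{4n}-2t_{|i|},\qquad |i|\leq n/2.
\end{equation}

On the other hand, $Y$ bounds the negative definite manifold $X$. By \cite[Theorem 9.6]{OS:Absolute}, every spin$^c$ structure $\mathfrak s$ on $X$ satisfies
\[
c_1(\mathfrak s)^2+b_2(X)\leq4\,d(Y,\mathfrak s|_Y).
\]
Taking $\mathfrak s$ to be the spin structure, we find that some correction term of $Y$ is at least $(n-1)/4$. The first term on the right of (\ref{eqn:d}) equals $(n-1)/4$ when $i=0$, and is smaller otherwise. Hence $t_0=0$, and $\kappa$ is trivial.
\end{proof}

By Claims~\ref{claim:knot} and~\ref{claim:unknot}, $\Sigma(L)$ is the lens space $L(n,1)$, up to orientation. Hodgson and Rubinstein proved that a lens space is the double branched cover of only one link in $S^3$, namely the corresponding two-bridge link \cite{HR}. Therefore $L$ is $T(2,\pm n)$.
\end{proof}

\begin{remark}
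The word ``formal'' cannot be dropped from Theorem~\ref{thm:definite}. The fibers of $T(3,4)$ and $T(3,5)$ are definite, with lattices $E_6$ and $E_8$, and the double branched covers of these knots are $L$-spaces. Their Alexander polynomials are not of the stated form.
\end{remark}

\section{Quasi-alternating knots}\label{sec:qa}

Let $K$ be a quasi-alternating knot of genus $g\geq1$. Manolescu and Ozsv\'ath proved that $\hfk(K)$ is supported on the single diagonal determined by the signature \cite{MO}. Consequently
\[
\dim\hfk(K,s)=|a_s|\qquad\text{and}\qquad|\tau(K)|=\tfrac12|\sigma(K)|.
\]
Since knot Floer homology detects the genus \cite{OS:Genus}, we have $a_g\neq0$, and $a_s=0$ for $s>g$.

By a result of Petkova \cite[Lemma 7]{Petkova}, the knot Floer complex of a thin knot is a direct sum of one staircase and a number of squares. The staircase has one generator in each Alexander grading $s$ with $|s|\leq|\tau(K)|$. A square has four generators, in gradings $s+1,s,s,s-1$ for some $s$. Let $q$ be the number of squares which reach grading $g$. Let $\epsilon=1$ if $|\sigma(K)|=2g$, and let $\epsilon=0$ otherwise. Counting generators in the top two gradings gives
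\begin{equation}\label{eqn:top}
|a_g|=\epsilon+q,\qquad |a_{g-1}|\geq\epsilon+2q.
\end{equation}
We consider two cases, according to whether $q$ vanishes.

\subsection{Knots with a square in the top grading}
If $q\geq1$, then (\ref{eqn:top}) gives $|a_{g-1}|\geq|a_g|+q>|a_g|$, as required by Theorem~\ref{thm:second}.

\subsection{Knots with no square in the top grading}
Suppose that $q=0$. As $a_g\neq0$, (\ref{eqn:top}) gives $\epsilon=1$ and $|a_g|=1$. Let $V$ be a Seifert matrix for a genus $g$ Seifert surface of $K$. Then $|\det V|=|a_g|=1$, and the $2g\times2g$ matrix $V+V^T$ is definite because $|\sigma(K)|=2g$. Since $\Sigma(K)$ is a formal $L$-space, Theorem~\ref{thm:definite} applies.

By Lemma~\ref{lem:statesum}, $|a_{g-1}|$ is the number of tangles $k$. If $k\geq2$, then $|a_{g-1}|>|a_g|$. If $k=1$, then $K=T(2,\pm(2g+1))$ by Lemma~\ref{lem:onetangle}. This proves Theorem~\ref{thm:second}.

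In both cases, a non-trivial quasi-alternating knot other than $T(2,2n+1)$ has $|a_{g-1}|\geq2$, so it is not an $L$-space knot. Theorem~\ref{thm:main} follows.

\end{document}
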